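\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}
\usepackage{titlesec}
\titleformat*{\section}{\Large\centering\normalfont\scshape}
\titleformat{\subsection}[runin]{\large\raggedright\itshape}{\thesubsection}{1em}{}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}[1]{\mathbb{P}\left[#1\right]}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Finite-sample deviations of self-normalized sums,\\ for every distribution}
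\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A self-normalized sum is the sum of $n$ i.i.d.\ random variables divided by the square root of the sum of their squares. Jing, Shao and Zhou (2008) sought a moderate deviation theorem for this ratio that holds for all distributions, and obtained one for the centered Feller class. We prove the universal theorem. The logarithm of the tail probability equals their rate, up to an error that is uniform over distributions and sample sizes, and neither term of the error can be dropped. The result holds in every fixed dimension, so it also covers Hotelling's statistic. We deduce an integral test that gives the constant in the self-normalized law of the iterated logarithm for an arbitrary distribution. The main tool is a multivariate Chernoff bound that holds in all directions at once after a bounded number of sample points are trimmed.
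\end{abstract}

\section{Introduction}

Let $X,X_1,X_2,\dots$ be i.i.d.\ real random variables, and put $S_n=\sum_{i\le n}X_i$ and $V_n^2=\sum_{i\le n}X_i^2$. We are interested in the tail of $S_n/V_n$, which is a monotone function of Student's statistic. This tail can be exponentially small even if $X$ has no moments.

Shao \cite{Shao97} found the exponential rate of $\Pr{S_n/V_n\ge x}$ for arbitrary distributions when $x$ is proportional to $\sqrt n$. In the moderate range $1\ll x\ll\sqrt n$, he needed $X$ to be attracted to a normal or stable law. Jing, Shao and Zhou \cite{JSZ08} set out to remove such conditions. They put forward the single formula
\begin{equation}\label{eq:JSZ}
\log\Pr{\frac{S_n}{V_n}\ge x_n}\sim-n\,\lambda\!\left(\frac{x_n^2}{n}\right),\qquad
\lambda(s)=\inf_{b\ge0}\,\sup_{t\ge0}\left\{ts-\log\E\, e^{t(2bX-b^2X^2)}\right\},
\end{equation}
and established it in the centered Feller class. Roughly, this class consists of the laws for which $S_n$ can be scaled, without centering, so as to be stochastically compact. The problem of a theorem valid for all distributions remained; see also the survey \cite{SW13}.

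This paper solves that problem. Our approach adapts the analysis of the trimmed mean by Oliveira, Orenstein and Rico \cite{OOR25}, in which conditioning on order statistics produces a bounded i.i.d.\ sample. We obtain three results.
\begin{itemize}
\item[\S\ref{sub:intro:dev}] Formula (\ref{eq:JSZ}) holds for every distribution, whenever $1\ll x_n\ll\sqrt n$ and the probability tends to zero. This follows from a two-sided finite-sample estimate, which is also valid for random vectors.
\item[\S\ref{sub:intro:LIL}] For every distribution and every increasing normalization between $1$ and $\sqrt n$, the almost sure upper limit of the self-normalized sum is given by an integral test.
\item[\S\ref{sub:intro:chernoff}] For an arbitrary sample in $\R^D$, Chernoff's bound holds in all directions simultaneously, up to a correction involving $D$ sample points.
\end{itemize}
Precise statements follow.

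\subsection{A universal deviation estimate.}\label{sub:intro:dev}
From now on $X,X_1,X_2,\dots$ are i.i.d.\ in $\R^d$ with law $P$, and $\Theta\subset\R^d$ is a nonempty cone: $b\theta\in\Theta$ for all $\theta\in\Theta$ and $b\ge0$. Write $\varphi(z):=2z-z^2=1-(1-z)^2$. Our statistic is
\begin{equation}\label{eq:defW}
W_n:=\sup_{\theta\in\Theta}\frac{\left(\sum_{i\le n}\ip{\theta}{X_i}\right)_+^2}{\sum_{i\le n}\ip{\theta}{X_i}^2}
=\sup_{\theta\in\Theta}\sum_{i=1}^n\varphi(\ip{\theta}{X_i})\in[0,n],
\end{equation}
with $0/0=0$. The second expression comes from optimizing the length of $\theta$, as in \cite{Shao97}. If $d=1$ and $\Theta=[0,\infty)$, then $W_n=(S_n/V_n)_+^2$. If $\Theta=\R^d$, then Hotelling's $T^2$ equals $(n-1)W_n/(n-W_n)$ whenever it is defined. Set
\[
I_\theta(s):=\sup_{t\ge0}\left\{ts-\log\E\, e^{t\varphi(\ip{\theta}{X})}\right\},\qquad
\lambda(s):=\inf_{\theta\in\Theta}I_\theta(s),\qquad \Lambda_n(y):=n\lambda(y/n).
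\]
We assume throughout that $\Pr{\ip{\theta}{X}>0}>0$ for some $\theta\in\Theta$, as otherwise $W_n=0$ almost surely. No other condition is imposed on $P$.

\begin{theorem}[Proof in \S\ref{subsub:proof:main}]\label{thm:main}
For every $d\ge1$ and $\tau\in(0,1/2]$ there is a constant $C=C(d,\tau)$ with the following property. For all $P$, $\Theta$ and $n$, and all $C\le y\le(1-\tau)n$,
\[
\Big|\log\Pr{W_n\ge y}+\Lambda_n(y)\Big|\le C\left(\log\big(2+\Lambda_n(y)\big)+\frac{\Lambda_n(y)}{y}\right).
\]
\end{theorem}

The sample size does not enter the error except through $\Lambda_n(y)$. Both error terms are needed, already for $d=1$: the first for random signs and the second for very heavy tails (Appendix \ref{sec:examples}). The following consequence is immediate.

\begin{corollary}\label{cor:ratio}
Fix $d$, and let $y_n\to\infty$ with $\limsup y_n/n<1$. The law $P$ may depend on $n$. Then $\Pr{W_n\ge y_n}\to0$ if and only if $\Lambda_n(y_n)\to\infty$, and in that case
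\[
\frac{\log\Pr{W_n\ge y_n}}{\Lambda_n(y_n)}\longrightarrow-1 .
\]
\end{corollary}

Thus (\ref{eq:JSZ}) is correct along every sequence for which the event is rare. Some such proviso is unavoidable: if $X$ is Gaussian with positive mean, then $\lambda$ vanishes near $0$ while the probability is below $1$. In the centered Feller class $S_n/V_n$ is tight \cite{GGM97}, so the proviso is automatic there.

\subsection{A universal law of the iterated logarithm.}\label{sub:intro:LIL}
The almost sure growth of $W_n$ is governed by the same function $\lambda$.

\begin{theorem}[Proof in \S\ref{sub:proof:LIL}]\label{thm:LIL}
Let $(y_n)$ be a positive nondecreasing sequence with $y_n\to\infty$ and $y_n/n\to0$. For every $P$ and $\Theta$, almost surely,
\[
\limsup_{n\to\infty}\frac{W_n}{y_n}=\sup\left\{c\ge0\,:\,\sum_{n\ge1}\frac1n\,e^{-\Lambda_n(cy_n)}=\infty\right\}\in[0,\infty].
\]
\end{theorem}

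The classical normalization is $y_n=\log\log n$. It is adequate for all tight self-normalized sums, and tightness can itself be read from $\lambda$.

\begin{corollary}[Proof in \S\ref{sub:proof:tight}]\label{cor:tight}
Let $\beta:=\liminf_{s\downarrow0}\lambda(s)/s$. The following are equivalent:
\begin{enumerate}[(i)]
\item the sequence $(W_n)$ is tight;
\item $\beta>0$;
\item there are $c,C>0$ such that $\sup_n\Pr{W_n\ge y}\le Ce^{-cy}$ for all $y\ge0$.
\end{enumerate}
When they hold, $\limsup W_n/\log\log n\le1/\beta$ almost surely, with equality if $\lambda(s)/s$ has a limit in $[0,\infty]$ as $s\downarrow0$.
\end{corollary}

For $|S_n|/V_n$ in dimension one, the equivalence of (i) and (iii) is due to Gin\'e, G\"otze and Mason \cite{GGM97}, and the finiteness of the upper limit is due to Gin\'e and Mason \cite{GM98}.

\subsection{A trimmed Chernoff bound.}\label{sub:intro:chernoff}
Let $Z,Z_1,\dots,Z_n$ be i.i.d.\ in $\R^D$, with $n>D$, and let $m:=n-D$. For $a\in\R^D$ and $u\ge0$ define
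\begin{equation}\label{eq:defH}
H_u(a):=\inf_{t>0}\frac{u+m\log\E\, e^{t\ip{a}{Z}}}{t}.
\end{equation}
Chernoff's bound says that, for a \emph{fixed} $a$, a sum of $m$ copies of $\ip{a}{Z}$ exceeds $H_u(a)$ with probability at most $e^{-u}$. In \S\ref{sub:pivots} we select $D$ indices $i_1,\dots,i_D$ from the sample, called pivots, by a rule that does not depend on $a$ or on the distribution.

\begin{theorem}[Proof in \S\ref{sub:master}]\label{thm:master}
For every law of $Z$ and every $u\ge0$, with probability at least $1-2^{D^2+11D}(u+2)^{3D}e^{-u}$,
\[
\forall a\in\R^D:\qquad\sum_{i\notin\{i_1,\dots,i_D\}}\ip{a}{Z_i}\le H_u(a)+\max_{j\le D}|\ip{a}{Z_{i_j}}| .
\]
On the same event, the full sum satisfies
\begin{equation}\label{eq:fullsum}
\forall a\in\R^D:\qquad\sum_{i=1}^n\ip{a}{Z_i}\le H_u(a)+2\sum_{j=1}^D\ip{a}{Z_{i_j}}_+ .
\end{equation}
\end{theorem}

Only positive parts appear in (\ref{eq:fullsum}). This suits self-normalization, because the summands in (\ref{eq:defW}) are bounded above by $1$.

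\subsection{Technical and conceptual contributions.}
By (\ref{eq:defW}), the event $\{W_n\ge y\}$ is essentially a union over $\theta$ of events whose probabilities are at most $e^{-\Lambda_n(y)}$. The difficulty is to pay for this union. For a general law, the relevant values of $\theta$ are spread over an uncontrolled number of scales.

The starting point of \cite{OOR25} is that, given the two order statistics at which a sample is trimmed, the retained points are i.i.d.\ from a compactly supported law. Concentration inequalities then apply conditionally. We use this device with two changes. First, order statistics are replaced by pivots, chosen by the column pivoting rule of Businger and Golub \cite{BG65} and applied to the vectors $(X_i,X_iX_i^\top)$. Given the pivots, the other points are i.i.d., and they are bounded in every direction in terms of the pivots. The union over $\theta$ then has only polynomial cost. Second, we do not compare the moments of the conditional and original laws, since the latter may be infinite. We instead add the cost of conditioning to the Chernoff exponent. This cost is dominated by a Gamma variable for every $P$, and it contributes one more polynomial factor.

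Removing the pivots changes the level $y$ by a bounded amount. Our second ingredient shows that this is harmless: $\lambda$ satisfies a Lipschitz estimate with distribution-free constants (Proposition \ref{prop:lipschitz}). The same estimate yields exponential tilts with bounded likelihood ratios, which give the lower bound.

\subsection{Additional background.}

\subsubsection{Self-normalized deviations}
General references are \cite{PLS09,SW13}. Dembo and Shao \cite{DS06} proved large deviations for Hotelling's statistic, and moderate deviations in the generalized domain of attraction of the normal law. Taking $y=sn$ in Theorem \ref{thm:main} gives the large deviation rate $\lambda(s)$ with error $O(\log n/n)$. Under moment assumptions one can do better than logarithmic asymptotics and compare the tail with a Gaussian or chi-squared tail; see \cite{JSW03} and the recent work \cite{LSSX26}. Our results do not replace these. The recent papers \cite{LPZ26,WZ26} study when Hotelling's statistic has its classical limiting law.

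Griffin and Kuelbs \cite{GK89} proved the self-normalized law of the iterated logarithm in the domain of attraction of the normal law. Shao \cite{Shao97} found the constants for stable domains of attraction, and \cite{JSZ08} contains a further extension. To our knowledge, neither Theorem \ref{thm:main} nor Theorem \ref{thm:LIL} was known for arbitrary distributions, even when $d=1$.

\subsubsection{Related tools}
Without exponential moments, the upper bound in Cram\'er's theorem can fail for closed sets in higher dimensions \cite{Din91}; see also \cite{Sla88}. Theorem \ref{thm:master} provides a substitute. Conditioning on a few sample points that determine a region containing all the others is familiar from scenario optimization \cite{CG08} and stable sample compression \cite{BHMZ20}. Our lower bound uses tilting and the Berry--Esseen theorem in the manner of \cite{BR60}, together with an inequality of Feige \cite{Fei06}.

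\subsection{Organization.}
Section \ref{sec:prelim} collects standard facts. Section \ref{sec:pivots} defines the pivots and describes the sample conditionally on them. Section \ref{sec:rate} studies $\lambda$ and proves a lower bound in a fixed direction. Theorems \ref{thm:master} and \ref{thm:main} are proved in Section \ref{sec:dev}, and the results of \S\ref{sub:intro:LIL} in Section \ref{sec:LIL}. The Appendix shows that both error terms in Theorem \ref{thm:main} occur.

\section{Preliminaries}\label{sec:prelim}

\subsection{General notation.}
We write $z_+=\max\{z,0\}$, $\E_Q$ for expectation when $X$ has law $Q$, and $\Phi$ for the standard normal distribution function. The value of $C$ may change between occurrences; its dependence on parameters is indicated in each proof.

The function $\lambda$ is nonnegative and nondecreasing, and $\lambda(0)=0$. It is finite on $[0,1)$. Indeed, for $s<1$ our standing assumption lets us scale $\theta$ so that $p:=\Pr{\varphi(\ip{\theta}{X})\ge s}>0$, and then $I_\theta(s)\le\log(1/p)$.

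\subsection{Facts about relative entropy.}
Let $Q\ll P$, $\ell:=\log(dQ/dP)$ and $\KL(Q\|P):=\E_Q\ell$. The function $\chi(z):=e^{-z}-1+z$ satisfies
\begin{equation}\label{eq:chi}
\E_Q\,\chi(\ell)\le\KL(Q\|P),\qquad \chi(z)\ge\frac{z^2}{e}\ \text{ for }z\le1,\qquad\chi(z)\ge\frac{|z|}{e}\ \text{ for }|z|\ge1 .
\end{equation}
The first inequality holds because $\E_Qe^{-\ell}\le1$. We also need the usual variational description of the Chernoff exponent; compare \cite{Csi84}.

\begin{lemma}\label{lem:dual}
Fix $\theta$, and let $\xi:=\varphi(\ip{\theta}{X})$ and $\psi(t):=\log\E e^{t\xi}$.
\begin{enumerate}[(a)]
\item If $\E_Q\xi\ge s$, then $I_\theta(s)\le\KL(Q\|P)$.
\item If $I_\theta(s)<\infty$, there is a $Q$ with $\E_Q\xi\ge s$ and $\KL(Q\|P)=I_\theta(s)$.
\item If $I_\theta(s')<\infty$ for some $s'>s$, then in (b) we can take $dQ/dP=e^{t\xi-\psi(t)}$ with $t\ge0$, and with $\E_Q\xi=s$ when $t>0$.
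\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is the Gibbs inequality $t\E_Q\xi-\psi(t)\le\KL(Q\|P)$. If $\E\xi\ge s$, take $Q=P$. Otherwise let $s^*\le1$ be the essential supremum of $\xi$, and note that $I_\theta=\infty$ on $(s^*,\infty)$. The derivative $\psi'$ is continuous on $(0,\infty)$, with limits $\E\xi\in[-\infty,s)$ at $0$ and $s^*$ at $\infty$. If $s<s^*$, which is always so in (c), choose $t$ with $\psi'(t)=s$. The corresponding tilt has entropy $ts-\psi(t)=I_\theta(s)$. If $s=s^*$, then $I_\theta(s)=-\log\Pr{\xi=s^*}$ and we take $Q=P(\,\cdot\mid\xi=s^*)$.
\end{proof}

\subsection{Two inequalities for i.i.d.\ sums.}
The first is the Berry--Esseen theorem. If $L$ is a sum of $m$ i.i.d.\ copies of $\ell$ and has variance $\sigma^2>0$, then the distribution function of $(L-\E L)/\sigma$ differs from $\Phi$ by at most $m\E|\ell-\E\ell|^3/\sigma^3$. The second needs only a first moment.

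\begin{theorem}[Feige {\cite[Theorem 1]{Fei06}}]\label{thm:feige}
If $\eta_1,\dots,\eta_m$ are independent and nonnegative with $\E\eta_i\le1$, then $\Pr{\sum_i\eta_i<\sum_i\E\eta_i+1}\ge1/13$.
\end{theorem}

Taking $\eta_i=1-\xi_i$, we see that for i.i.d.\ variables $\xi_i\le1$ with $\E\xi_i\ge s\ge0$,
\begin{equation}\label{eq:feige}
\Pr{\xi_1+\dots+\xi_m\ge ms-1}\ge\frac1{13}.
\end{equation}

\section{Pivots: first steps}\label{sec:pivots}

In this section $Z_1,\dots,Z_n$ are i.i.d.\ in $\R^D$ with law $P_Z$, and $m=n-D\ge1$. To break ties, we attach to them i.i.d.\ uniform marks $U_1,\dots,U_n\in(0,1)$, independent of the sample.

\subsection{Definitions.}\label{sub:pivots}

\begin{definition}[Pivots]
For $j=1,\dots,D$ in turn, let
\[
\rho_j(z):=\operatorname{dist}\big(z,\operatorname{span}\{Z_{i_1},\dots,Z_{i_{j-1}}\}\big),
\]
and let $i_j$ be the index outside $\{i_1,\dots,i_{j-1}\}$ for which $(\rho_j(Z_i),U_i)$ is largest in lexicographic order. We call $i_1,\dots,i_D$ the \emph{pivots}, and write $\mathcal G$ for the $\sigma$-field generated by $(i_j,Z_{i_j},U_{i_j})_{j\le D}$.
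\end{definition}

When $D=1$, the pivot is a sample point of largest absolute value.

\subsection{The conditional law of the sample.}
The next proposition is our vector version of the conditional i.i.d.\ property used in \cite{OOR25}.

\begin{proposition}\label{prop:conditional}
There are a $\mathcal G$-measurable probability measure $P_*$ on $\R^D$ and a $\mathcal G$-measurable random variable $G\ge0$ such that the following hold almost surely.
\begin{enumerate}[(a)]
\item Given $\mathcal G$, the $m$ non-pivot points are i.i.d.\ with law $P_*$.
\item $P_*\le e^{G/m}P_Z$, and $G$ is at most a sum of $D$ independent standard exponential variables.
\item For $P_*$-almost every $z$ and all $a\in\R^D$, we have $|\ip{a}{z}|\le2^D\max_{j\le D}|\ip{a}{Z_{i_j}}|$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mu_0$ be the law of $(Z_1,U_1)$. Suppose that, given the first $j-1$ pivots, the other $n-j+1$ marked points are i.i.d.\ with a law $\mu_{j-1}\ll\mu_0$. The pair $(\rho_j(Z),U)$ has no atoms under $\mu_{j-1}$. Hence the $\mu_{j-1}$-mass of the set lying lexicographically below a sampled point is uniform on $(0,1)$.

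Let $E_j$ be the set lying below the $j$-th pivot, and $p_j:=\mu_{j-1}(E_j)$. Then $p_j$ is the maximum of $n-j+1$ independent uniform variables, so $-(n-j+1)\log p_j$ is standard exponential and independent of the earlier pivots. Given the $j$-th pivot, the remaining points are i.i.d.\ with law $\mu_j:=\mu_{j-1}(\,\cdot\mid E_j)$. This continues the induction. Take for $P_*$ the first marginal of $\mu_D$, and set $G:=-m\sum_j\log p_j$. Since $\mu_D\le\mu_0/(p_1\cdots p_D)$ and $m\le n-j+1$, we obtain (a) and (b).

For (c), write $z_j:=Z_{i_j}$ and $r_j:=\rho_j(z_j)$, so that $r_1\ge\dots\ge r_D\ge0$. For $P_*$-almost every $z$ we have $\rho_j(z)\le r_j$ for all $j$. Let $k$ be the number of nonzero $r_j$. Then $z=\sum_{j\le k}c_jz_j$ for some coefficients $c_j$, either because $k=D$ or because $\rho_{k+1}(z)=0$. Let $e_1,\dots,e_k$ be the Gram--Schmidt basis of $z_1,\dots,z_k$. We have $\ip{z_j}{e_j}=r_j$ and $\ip{z_l}{e_j}=0$ for $l<j$. Moreover $|\ip{z}{e_j}|\le r_j$, and $|\ip{z_l}{e_j}|\le r_j$ for $l>j$. Taking the inner product of $z$ with $e_j$ therefore gives $|c_j|\le1+\sum_{l>j}|c_l|$. Backward induction yields $\sum_j|c_j|\le2^k-1$, and (c) follows.
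\end{proof}

\section{The rate function and related quantities}\label{sec:rate}

We now return to $X$, $P$ and $\Theta$. No constant in this section depends on these objects or on $d$.

\subsection{Regularity of the rate function.}

\begin{proposition}\label{prop:lipschitz}
For each $\tau\in(0,1/2]$ there are $c_\tau,C_\tau>0$ such that, if $0<\delta\le c_\tau s$ and $s+\delta\le1-\tau$, then
\[
\lambda(s+\delta)\le\lambda(s)+C_\tau\,\delta\left(1+\frac{\lambda(s)}{s}\right).
\]
\end{proposition}
\begin{proof}
Take $\theta\in\Theta$ with $K:=I_\theta(s)<\infty$, and let $Q$ be given by Lemma \ref{lem:dual}(b). Since $\E_Q\varphi(\ip{\theta}{X})\ge s>0$, the variable $\ip{\theta}{X}$ has a finite second moment and a positive mean under $Q$. Let $Y$ be the positive multiple of it for which
\[
\E_QY=\E_QY^2=:r .
\]
Then $r=\max_{b\ge0}\E_Q\varphi(bY)\ge s$. If $r\ge s+\delta$, Lemma \ref{lem:dual}(a) gives $\lambda(s+\delta)\le K$. So assume $s\le r\le1-\tau$. We will perturb $Q$ so as to increase $r$ by $\delta$.

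\medskip\noindent\underline{Step 1: a direction of perturbation.} Put $R:=\sqrt{8/\tau}\ge4$ and $c_0:=\tau/(4R)$. We construct a function $h$ of $Y$ with $\E_Qh=0$, $|h|\le1$ and $\E_Qh^2\le r$, such that
\begin{equation}\label{eq:AB}
A:=\frac{\E_Q[Yh]}{r}\quad\text{and}\quad B:=\frac{\E_Q[Y^2h]}{r}\quad\text{satisfy}\quad c_0\le\max\{|A|,|B|\}\le1 .
\end{equation}
The upper bound in (\ref{eq:AB}) follows from the conditions on $h$.

If $\E_Q[Y^2\one_{|Y|>R}]\ge\tau r/4$, let $h:=\one_{|Y|>R}-Q(|Y|>R)$. As $Q(|Y|>R)\le r/R^2\le\tau/8$, we get $B\ge\tau/8\ge c_0$. Otherwise, let $h:=(Y\one_{|Y|\le R}-\E_Q[Y\one_{|Y|\le R}])/(2R)$. In this case $\E_Q[Y\one_{|Y|\le R}]\le r+\tau r/(4R)\le1-3\tau/4$, so
\[
2RA=\frac{\E_Q[Y^2\one_{|Y|\le R}]}{r}-\E_Q[Y\one_{|Y|\le R}]\ge\frac\tau2 .
\]
The three conditions on $h$ are clear in both cases.

\medskip\noindent\underline{Step 2: gain and cost.} For $|\varepsilon|\le1/2$, define $dQ_\varepsilon:=(1+\varepsilon h)\,dQ$. Let $\alpha:=2A-B$ and $\gamma:=A-B$. Since $A=\alpha-\gamma$ and $B=\alpha-2\gamma$, we have $|\alpha|+2|\gamma|\ge c_0$. A direct computation gives
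\begin{equation}\label{eq:gain}
\max_{b\ge0}\E_{Q_\varepsilon}\varphi(bY)=r\,\frac{(1+\varepsilon A)^2}{1+\varepsilon B}
=r\left(1+\varepsilon\alpha+\frac{\varepsilon^2\gamma^2}{1+\varepsilon B}\right)\ge r\left(1+\varepsilon\alpha+\tfrac23\varepsilon^2\gamma^2\right).
\end{equation}
Let $\ell:=\log(dQ/dP)$ and $\kappa:=\E_Q[h\ell]$. The inequality $(1+z)\log(1+z)\le z+z^2$ gives
\begin{equation}\label{eq:cost}
\KL(Q_\varepsilon\|P)\le K+\varepsilon\kappa+\varepsilon^2r .
\end{equation}
Splitting according to whether $|\ell|\le1$ and using (\ref{eq:chi}), we find $|\kappa|\le\sqrt{eKr}+eK\le4(K+r)$.

\medskip\noindent\underline{Step 3: choice of $\varepsilon$.} Put $c_1:=c_0^2/24$, $c_\tau:=c_1/16$ and $\rho:=\delta/r\le c_\tau$.

If $|\alpha|\ge c_1/4$, take $\varepsilon:=\rho/\alpha$, so that $|\varepsilon|\le1/4$. Then (\ref{eq:gain}) is at least $r+\delta$, and
\[
\varepsilon\kappa+\varepsilon^2r\le5|\varepsilon|(K+r)\le\frac{20}{c_1}\,\delta\left(1+\frac Ks\right).
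\]

If $|\alpha|<c_1/4$, then $|\gamma|\ge c_0/4$ and so $\frac23\gamma^2\ge c_1$. The equation $c_1\varepsilon^2+\alpha\varepsilon=\rho$ has one positive and one negative root. Both have absolute value at most $|\alpha|/c_1+\sqrt{\rho/c_1}\le1/2$, and both make (\ref{eq:gain}) at least $r+\delta$. Choose a root for which $\varepsilon(\kappa-\alpha r/c_1)\le0$. Then
\[
\varepsilon\kappa+\varepsilon^2r\le\frac r{c_1}\,(\alpha\varepsilon+c_1\varepsilon^2)=\frac\delta{c_1}.
\]

In either case, (\ref{eq:cost}) and Lemma \ref{lem:dual}(a) give $\lambda(s+\delta)\le K+(20/c_1)\,\delta\,(1+K/s)$. Take the infimum over $\theta$ to conclude.
\end{proof}

\subsection{Nearly optimal tilts.}
The infimum defining $\lambda$ need not be attained. However, it can be approached by tilts whose likelihood ratios are under control.

\begin{proposition}\label{prop:tilt}
Let $\tau\in(0,1/2]$, $s\in(0,1-\tau]$ and $\varepsilon>0$. There are $\theta\in\Theta$ and a tilt $Q$ as in Lemma \ref{lem:dual}(c) such that
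\[
\KL(Q\|P)\le\lambda(s)+\varepsilon\qquad\text{and}\qquad\log\frac{dQ}{dP}\le C'_\tau\left(1+\frac{\lambda(s)}s\right),
\]
where $C'_\tau\ge1$ depends only on $\tau$.
\end{proposition}
\begin{proof}
Let $T:=1+C_{\tau/2}(1+\lambda(s)/s)$. Choose $0<\delta\le\min\{c_{\tau/2}s,\tau/2\}$ with $\delta T\le\min\{\varepsilon,1\}$. By Proposition \ref{prop:lipschitz}, some $\theta\in\Theta$ satisfies
\[
I_\theta(s+\delta)\le\lambda(s+\delta)+\delta\le\lambda(s)+\delta T .
\]
Apply Lemma \ref{lem:dual}(c) at level $s$. Then $\KL(Q\|P)=I_\theta(s)\le\lambda(s)+\delta T$, which proves the first claim. The second is trivial if $t=0$. If $t>0$, then
\[
I_\theta(s+\delta)\ge t(s+\delta)-\psi(t)=I_\theta(s)+t\delta\ge\lambda(s)+t\delta ,
\]
so $t\le T$. Hence $\log(dQ/dP)=t(\xi-s)+\KL(Q\|P)\le T+\lambda(s)+1$.
\end{proof}

\subsection{A lower bound in a fixed direction.}

\begin{proposition}\label{prop:lower}
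Let $s\ge0$, and let $Q$ be a tilt as in Lemma \ref{lem:dual}(c). Write $K:=\KL(Q\|P)$, and suppose that $\ell:=\log(dQ/dP)\le M$ for some $M\ge1$. Then, for every $m\ge1$ and a universal constant $C$,
\[
\Pr{\sum_{i=1}^m\varphi(\ip{\theta}{X_i})\ge ms-1}\ge\exp\Big(-mK-C\big(M+\log(2+mK)\big)\Big).
\]
\end{proposition}
\begin{proof}
Write $\xi_i:=\varphi(\ip{\theta}{X_i})$. If $t=0$, the claim follows from (\ref{eq:feige}). Assume $t>0$ and work under the product law $Q^m$. The log-likelihood ratio $L:=\sum_i\ell(X_i)$ satisfies $L-mK=t(\sum_i\xi_i-ms)$. By (\ref{eq:chi}) we have $\ell^2\le eM\chi(\ell)$, so the variance $\sigma^2$ of $L$ is at most $eMmK$.

Let $w:=M+2\log(2+mK)$, and note that $0\le K\le M$. On $\{\ell\ge-w\}$ we have $|\ell-K|\le2w$. On $\{\ell<-w\}$ we have $|\ell-K|^3\le8|\ell|^3\le Ce^{-w/2}\chi(\ell)$. Therefore
\[
m\,\E_Q|\ell-K|^3\le2w\sigma^2+Ce^{-w/2}mK\le2w\sigma^2+C .
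\]
If $\sigma\ge1$, this is at most $C_1w\sigma^2$ for a universal $C_1\ge1$. Put $J:=10C_1w$, and consider the event
\[
E:=\Big\{\sum_i\xi_i\ge ms-1,\quad L\le mK+6J\Big\}.
\]

Suppose first that $\sigma\ge J$. The Berry--Esseen theorem, together with $\Phi(z)-\frac12\ge z/3$ on $[0,1]$, gives
\[
Q^m(E)\ge Q^m(0\le L-mK\le J)\ge\frac J{3\sigma}-\frac{2C_1w}{\sigma}\ge\frac J{8\sigma}\ge\frac1{2+mK}.
\]
The last step uses $J\ge10M$ and $\sigma^2\le eMmK$. If instead $\sigma<J$, then (\ref{eq:feige}) and Chebyshev's inequality give $Q^m(E)\ge\frac1{13}-\frac1{36}\ge\frac1{21}$. In both cases
\[
P^m(E)=\E_{Q^m}[e^{-L}\one_E]\ge\frac{e^{-mK-6J}}{21(2+mK)} .\qedhere
\]
\end{proof}

\section{Deviation bounds}\label{sec:dev}

\subsection{The master theorem.}\label{sub:master}
We first prove a uniform Chernoff bound for bounded vectors. It will then be applied conditionally on the pivots.

\begin{proposition}\label{prop:bounded}
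Let $Z_1,\dots,Z_m$ be i.i.d.\ from a compactly supported law $P_*$ on $\R^D$. Define $H^*_u$ by (\ref{eq:defH}) with $Z\sim P_*$, and let $M_*(a)$ be the essential supremum of $|\ip{a}{Z}|$. For $u\ge0$ and $\delta\in(0,1]$, with probability at least $1-(216(u+2)^2/\delta)^De^{-u}$,
\[
\forall a\in\R^D:\qquad\sum_{i=1}^m\ip{a}{Z_i}\le H^*_{u+1}(a)+2\delta M_*(a).
\]
\end{proposition}
\begin{proof}
Centering $Z$ shifts the sum and $H_{u+1}^*(a)$ by the same amount. We may therefore assume $\E Z=0$, provided we prove the bound with $\delta\Delta(a)$ as its last term, where $\Delta(a)\le2M_*(a)$ is the essential supremum of $|\ip{a}{Z}|$ after centering. We may also replace $\R^D$ by the linear span of the support. Then
\[
N(a):=\sigma(a)+\Delta(a),\qquad\text{where }\sigma(a)^2:=m\,\E\ip{a}{Z}^2,
\]
is a norm. By homogeneity it suffices to consider $N(a)=1$.

Write $\psi_a(t):=\log\E e^{t\ip{a}{Z}}$. For $|z|\le1$ we have $1+z+z^2/e\le e^z\le1+z+z^2$, and hence
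\begin{equation}\label{eq:psi}
\frac{t^2\sigma(a)^2}6\le m\psi_a(t)\le t^2\sigma(a)^2\qquad\text{whenever }0\le t\Delta(a)\le1 .
\end{equation}
The choice $t=1/N(a)$ shows that $H^*_u(a)\le(u+1)N(a)$. Also, $H^*_u$ is subadditive. Indeed, it is the infimum over $r>0$ of $r(u+m\log\E e^{\ip{a}{Z}/r})$, which is jointly convex and positively homogeneous in $(a,r)$.

\medskip\noindent\underline{Step 1: a net.} Let $\eta:=\delta/(24(u+2))$ and $\varepsilon:=\eta/(3(u+2))$. The unit sphere of $N$ has an $\varepsilon$-net with at most $(3/\varepsilon)^D=(216(u+2)^2/\delta)^D$ points. Write $F(a):=\sum_i\ip{a}{Z_i}$. By Chernoff's bound and a union bound, with the stated probability we have $F(a')\le H^*_u(a')$ for all $a'$ in the net.

On this event, $F^*:=\sup_{N(a)\le1}F(a)$ satisfies $F^*\le u+1+\varepsilon F^*$, so $F^*\le2(u+1)$. Given $a$ with $N(a)=1$, choose $a'$ in the net with $N(a-a')\le\varepsilon$. Then
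\[
F(a)\le H^*_u(a')+\varepsilon F^*\le H^*_u(a)+H^*_u(a'-a)+\varepsilon F^*\le H^*_u(a)+3\varepsilon(u+1)\le H^*_u(a)+\eta .
\]

\noindent\underline{Step 2: absorbing the error.} It remains to show that, when $N(a)=1$,
\[
H^*_u(a)+\eta\le H^*_{u+1}(a)+\delta\Delta(a).
\]
This is clear if $\delta\Delta(a)\ge\eta$. Otherwise put $t_0:=\delta/\eta=24(u+2)$, so that $t_0\Delta(a)<1$ and $\sigma(a)\ge1/2$. For $0<t\le1/\eta$,
\[
\frac{u+1+m\psi_a(t)}t\ge H^*_u(a)+\frac1t\ge H^*_u(a)+\eta .
\]
For $t>1/\eta\ge t_0$, convexity of $\psi_a$ and (\ref{eq:psi}) give
\[
\frac{u+1+m\psi_a(t)}t\ge\frac{m\psi_a(t_0)}{t_0}\ge\frac{t_0}{24}=u+2\ge H^*_u(a)+\eta .
\]
Taking the infimum over $t$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:master}]
Condition on $\mathcal G$, and take $P_*$ and $G$ from Proposition \ref{prop:conditional}. Suppose that $G\le u-1$. Apply Proposition \ref{prop:bounded} to the non-pivot points, with $u-G-1$ in place of $u$ and with $\delta=2^{-D-1}$. Parts (b) and (c) of Proposition \ref{prop:conditional} give, for all $a$,
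\[
H^*_{u-G}(a)\le H_u(a)\qquad\text{and}\qquad2\delta M_*(a)\le\max_{j\le D}|\ip{a}{Z_{i_j}}| .
\]
So the first inequality of the theorem fails with conditional probability at most $Ae^{1+G-u}$, where $A:=(432\cdot2^D(u+2)^2)^D$. This bound is trivially true when $G>u-1$.

Let $\Gamma_k$ denote a sum of $k$ independent standard exponential variables. The unconditional probability of failure is at most
\[
eA\;\E\min\{1,e^{\Gamma_D-u}\}=eA\;\Pr{\Gamma_{D+1}>u}=eA\,e^{-u}\sum_{j=0}^D\frac{u^j}{j!}\le2^{D^2+11D}(u+2)^{3D}e^{-u}.
\]
To obtain (\ref{eq:fullsum}), add the pivots back and use $z+|z|=2z_+$.
\end{proof}

\subsection{Proof of the main estimate.}
The upper bound comes from the master theorem and the lower bound from Proposition \ref{prop:lower}. Each shifts the level by a constant, which Proposition \ref{prop:lipschitz} then removes.

\subsubsection{Proof of Theorem \ref{thm:main}}\label{subsub:proof:main}
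\begin{proof}
Constants depend only on $d$ and $\tau$. Write $\Lambda:=\Lambda_n(y)$ and $D:=d(d+3)/2$, and recall that $n\ge y$, where $y$ exceeds a large constant. Proposition \ref{prop:lipschitz}, applied with $\tau/2$, shows that $\Lambda^-:=\Lambda_n(y-2D)$ and $\Lambda^+:=\Lambda_n(y+1)$ satisfy
\begin{equation}\label{eq:shift}
\Lambda-C\left(1+\frac\Lambda y\right)\le\Lambda^-\le\Lambda\le\Lambda^+\le\Lambda+C\left(1+\frac\Lambda y\right).
\end{equation}

\noindent\underline{Upper bound.} Let $Z\in\R^D$ list the coordinates of $X$ and their products of degree two, including squares. Define $Z_i$ from $X_i$ in the same way. For each $\theta$ there is an $a_\theta\in\R^D$ with $\varphi(\ip{\theta}{X})=\ip{a_\theta}{Z}$.

Put $s:=(y-2D)/n$ and $m:=n-D$, and let $0\le u<m\lambda(s)$. For each $\theta\in\Theta$ we have $I_\theta(s)>u/m$. So some $t>0$ satisfies $ts-\log\E e^{t\ip{a_\theta}{Z}}>u/m$, which implies $H_u(a_\theta)<ms$. Since $\varphi\le1$, on the event (\ref{eq:fullsum}) we get
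\[
W_n\le ms+2D=y-Ds<y .
\]
Letting $u\uparrow m\lambda(s)=(1-D/n)\Lambda^-$, we conclude that
\[
\Pr{W_n\ge y}\le C\,(2+\Lambda^-)^{3D}\exp\big(-(1-D/n)\Lambda^-\big).
\]
This is also true, trivially, if $\lambda(s)=0$. Now use (\ref{eq:shift}) and $\Lambda^-/n\le\Lambda/y$.

\medskip\noindent\underline{Lower bound.} Apply Proposition \ref{prop:tilt} with $s=(y+1)/n\le1-\tau/2$ and $\varepsilon=1/n$. We obtain $\theta$ and $Q$ with $n\KL(Q\|P)\le\Lambda^++1$ and $\log(dQ/dP)\le C(1+\Lambda^+/y)$. By (\ref{eq:defW}) and Proposition \ref{prop:lower} with $m=n$,
\[
\Pr{W_n\ge y}\ge\exp\left(-\Lambda^+-C\left(\frac{\Lambda^+}y+\log(2+\Lambda^+)\right)\right).
\]
Another use of (\ref{eq:shift}) completes the proof.
\end{proof}

\section{The law of the iterated logarithm}\label{sec:LIL}

\subsection{A maximal inequality.}
Adding one large observation can make $W_n$ collapse. Deleting a small random fraction of the sample is unlikely to do so, and we therefore argue backwards in time.

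\begin{lemma}\label{lem:maximal}
Let $\delta\in(0,1/8)$ and $y\ge2/\delta$. For every $n$,
\[
\Pr{\max_{n\le k\le(1+\delta)n}W_k>y}\le2\,\Pr{W_n>(1-4\delta)y}.
\]
\end{lemma}
\begin{proof}
Let $E_k$ be the event that $k$ is the last index in the range with $W_k>y$. It is invariant under permutations of $X_1,\dots,X_k$. Fix an outcome in $E_k$. There is a $\theta\in\Theta$ such that the numbers $z_i:=\ip{\theta}{X_i}$ satisfy $\sum_{i\le k}z_i=\sum_{i\le k}z_i^2=:q>y$.

Permute the first $k$ observations uniformly at random, and let $R$ be the set of those sent to positions $n+1,\dots,k$. Since $(k-n)/k\le\delta$, the sum $\sum_{i\in R}z_i$ has mean at most $\delta q$ and variance at most $\delta q$. By Chebyshev's inequality it is at most $2\delta q$ with probability at least $1-1/(\delta q)\ge1/2$. In that case the permuted sample satisfies
\[
W_n\ge q-\sum_{i\in R}\varphi(z_i)\ge q-2\sum_{i\in R}z_i\ge(1-4\delta)q .
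\]
By exchangeability, $\Pr{E_k\cap\{W_n>(1-4\delta)y\}}\ge\Pr{E_k}/2$. Now sum over $k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LIL}.}\label{sub:proof:LIL}
\begin{proof}
Fix $c>0$ and $\delta\in(0,1/8)$, and write $L_n:=\Lambda_n(cy_n)$. Constants may depend on $d$ and $\delta$, and we consider only large $n$. We show that, almost surely,
\begin{align}
\sum_n\frac{e^{-L_n}}n<\infty\quad&\Longrightarrow\quad\limsup_n\frac{W_n}{y_n}\le\frac c{(1-2\delta)(1-4\delta)},\label{eq:LILup}\\
\sum_n\frac{e^{-L_n}}n=\infty\quad&\Longrightarrow\quad\limsup_n\frac{W_n}{y_n}\ge(1-2\delta)c .\label{eq:LILlow}
\end{align}
The series is nonincreasing in $c$, so the theorem follows on letting $\delta\downarrow0$.

\medskip\noindent\underline{Step 1: proof of (\ref{eq:LILup}).} Choose $n_0\ge2/\delta$, and let $n_{k+1}:=\lfloor(1+\delta)n_k\rfloor\ge(1+\delta/2)n_k$. Put $c':=c/(1-2\delta)$. By Lemma \ref{lem:maximal} and Theorem \ref{thm:main}, for large $k$,
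\[
p_k:=\Pr{\max_{n_k\le n\le n_{k+1}}W_n>\frac{c'y_{n_k}}{1-4\delta}}\le C\exp\big(-(1-\delta)\,n_k\,\lambda(c'y_{n_k}/n_k)\big).
\]
If $(1-2\delta)n_k\le n\le(1-\delta)n_k$, then $cy_n/n\le c'y_{n_k}/n_k$, and so $p_k\le Ce^{-L_n}$. Averaging over such $n$, we get
\[
p_k\le C\sum_{(1-2\delta)n_k\le n\le(1-\delta)n_k}\frac{e^{-L_n}}n .
\]
These ranges have bounded overlap, so $\sum_kp_k<\infty$. The Borel--Cantelli lemma and the monotonicity of $(y_n)$ give (\ref{eq:LILup}).

\medskip\noindent\underline{Step 2: block events.} Assume from now on that the series diverges. Apply Proposition \ref{prop:tilt} with $s=s_n:=cy_n/n\le1/2$ and $\varepsilon=1/n$. This gives $\theta_n$ and $Q_n$ with
\[
n\KL(Q_n\|P)\le L_n+1\qquad\text{and}\qquad\log\frac{dQ_n}{dP}\le C\left(1+\frac{L_n}{cy_n}\right).
\]
Let $\gamma:=\min\{\delta,1/400\}$ and $a_n:=\gamma n/(1+L_n)$. Let $m_n$ be the number of integers in $(a_n,(1-\delta)n]$, so that $(1-2\delta)n-1\le m_n\le(1-\delta)n$. Define
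\[
A_n:=\Big\{\sum_{i\le a_n}\varphi(\ip{\theta_n}{X_i})\ge-1\Big\},\qquad
B_n:=\Big\{\sum_{a_n<i\le(1-\delta)n}\varphi(\ip{\theta_n}{X_i})\ge m_ns_n-1\Big\}.
\]
If the sample is drawn from $Q_n$, then $A_n$ has probability at least $1/13$ by (\ref{eq:feige}). Since $a_n\KL(Q_n\|P)\le\gamma$, Pinsker's inequality gives
\[
\Pr{A_n}\ge\frac1{13}-\sqrt{\frac\gamma2}\ge\frac1{25}.
\]
Proposition \ref{prop:lower} and $y_n\to\infty$ give, for large $n$,
\begin{equation}\label{eq:Bn}
\Pr{B_n}\ge C^{-1}e^{-(1-\delta/2)L_n}.
\end{equation}
Finally, with $n':=\lfloor(1-\delta)n\rfloor$, on $A_n\cap B_n$ we have
\begin{equation}\label{eq:AnBn}
W_{n'}\ge m_ns_n-2\ge(1-2\delta)\,c\,y_{n'}-3 .
\end{equation}

\noindent\underline{Step 3: disjoint blocks.} We claim that there is a set $\mathcal K$ of integers such that the intervals $J_k:=(a_k,k]$, $k\in\mathcal K$, are disjoint and $\sum_{k\in\mathcal K}\Pr{B_k}=\infty$.

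If $L_n$ is bounded along a subsequence, then $a_n\to\infty$ along it, and any sufficiently sparse further subsequence works. Otherwise $L_n\to\infty$, and we can list the integers in nondecreasing order of $L_n$. Go through the list, and put $n$ in $\mathcal K$ if $J_n$ misses all the intervals chosen earlier.

For every $n$ there is then a $k\in\mathcal K$ with $L_k\le L_n$ and $J_k\cap J_n\ne\emptyset$. These two conditions imply $\max\{n/k,k/n\}\le(1+L_n)/\gamma$. Therefore
\[
e^{-L_n}\le e^{-(1-\delta/2)L_k}\,e^{-\delta L_n/2}\le C\,\Pr{B_k}\min\Big\{\frac nk,\frac kn\Big\},
\]
where we used (\ref{eq:Bn}). Since $\sum_nn^{-1}\min\{n/k,k/n\}\le2$ for each $k$, we obtain $\sum_ne^{-L_n}/n\le C\sum_{k\in\mathcal K}\Pr{B_k}$. This proves the claim.

\medskip\noindent\underline{Step 4: proof of (\ref{eq:LILlow}).} In this step all indices are in $\mathcal K$. The events $B_k$ are independent, so almost surely infinitely many of them occur. Moreover, $A_k$ is independent of the family $(B_j)_{j\ge k}$. Decomposing according to the last $B_k$ that occurs, as in \cite{BKS71}, we get
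\[
\Pr{\bigcup_{k_0\le k\le k_1}(A_k\cap B_k)}\ge\frac1{25}\,\Pr{\bigcup_{k_0\le k\le k_1}B_k}.
\]
Let $k_1\to\infty$ and then $k_0\to\infty$. With probability at least $1/25$, the event $A_k\cap B_k$ occurs for infinitely many $k$, and then $\limsup W_n/y_n\ge(1-2\delta)c$ by (\ref{eq:AnBn}). This upper limit is almost surely constant by the Hewitt--Savage law, which proves (\ref{eq:LILlow}).
\end{proof}

\subsection{Proof of Corollary \ref{cor:tight}.}\label{sub:proof:tight}
\begin{proof}
We use Theorem \ref{thm:main} with $\tau=1/2$, and call its constant $C$. It provides a $p_0>0$, depending only on $d$, such that $\Pr{W_n\ge y}\ge p_0$ whenever $C\le y\le n/2$ and $\Lambda_n(y)\le1$.

Under (i), choose $y_0\ge\max\{C,1\}$ with $\sup_n\Pr{W_n\ge y_0}<p_0$. Then $\lambda(y_0/n)>1/n$ for all $n\ge2y_0$. For $s\in(0,1/2]$, the choice $n=\lceil y_0/s\rceil$ gives $\lambda(s)\ge s/(2y_0)$, which proves (ii).

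Under (ii), monotonicity gives $\lambda(s)\ge cs$ on $(0,1/2]$ for some $c>0$. For large $y\le n$, Theorem \ref{thm:main} then yields $\Pr{W_n\ge y}\le\Pr{W_n\ge y/2}\le C'e^{-cy/4}$. As $W_n\le n$, this proves (iii), and (iii) clearly implies (i).

The last assertion follows from Theorem \ref{thm:LIL}, since $\sum_nn^{-1}(\log n)^{-p}$ converges exactly when $p>1$.
\end{proof}

\appendix
\section{The two error terms}\label{sec:examples}

In both examples $d=1$ and $\Theta=[0,\infty)$.

\subsection{Random signs.}
Let $X=\pm1$ with equal probabilities. By Lemma \ref{lem:dual}, $\lambda(s)$ is the relative entropy of a sign with mean $\sqrt s$ with respect to a fair sign, so $\lambda(s)\sim s/2$ as $s\downarrow0$. Fix $y$ and let $n\to\infty$. Then $\Lambda_n(y)\to y/2$, and
\[
\Pr{W_n\ge y}\to1-\Phi(\sqrt y)\le\frac{e^{-y/2}}{\sqrt{2\pi y}}.
\]
The left-hand side in Theorem \ref{thm:main} is thus eventually at least $\frac12\log y$, while $\Lambda_n(y)/y$ stays bounded. So the logarithmic term cannot be dropped.

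\subsection{Very heavy tails.}
Fix integers $k\le n$, put $y:=k-1/2$, and let $\log X$ be uniform on $[0,T]$, where $T\to\infty$. Consider the event that $\log X_1\in[T/2,T-1]$, that $\log X_2,\dots,\log X_k$ lie within a small distance $\eta(k)$ of $\log X_1$, and that all other $\log X_i$ are below $T/2$. On this event, the choice $\theta=1/X_1$ in (\ref{eq:defW}) shows that $W_n\ge y$. Hence
\[
\log\Pr{W_n\ge y}\ge-(k-1)\log T-O(1).
\]
On the other hand, for all $\theta\ge0$ and $t\ge0$,
\[
\E\, e^{t\varphi(\theta X)}\le1+\frac1T\int_0^2\big(e^{t\varphi(z)}-1\big)\frac{dz}z\le1+\frac{2te^t}T .
\]
Taking $t=\log(T/\log T)$ gives $\Lambda_n(y)\ge yt-n\log3=(y-o(1))\log T$. It follows that
\[
\log\Pr{W_n\ge y}+\Lambda_n(y)\ge\left(\frac12-o(1)\right)\frac{\Lambda_n(y)}y .
\]
Since $y$ is fixed and $\Lambda_n(y)\to\infty$, the term $\Lambda_n(y)/y$ cannot be dropped either.

\end{document}
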